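\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\title[Stable shrinkers for general targets]{Existence and stability of shrinkers for the harmonic map heat flow into general targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

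\begin{abstract}
We study self-similar blowup for the harmonic map heat flow into closed manifolds without symmetry. If $\pi_d(N)\neq0$ for some $d\geq 3$ and $N$ carries no stable harmonic cone of dimension at most $d$, we construct a smooth, linearly stable shrinker with values in $N$. For $d=3$, under an additional bound on the width of $N$, we prove nonlinear stability. On every closed three-manifold, every homotopy class of maps into $N$ then contains an open set of data that blow up at a single point in a self-similar way. This applies to all $\frac{8}{15}$-pinched three-dimensional targets, and to all metrics close to a bi-invariant one on a non-abelian compact Lie group.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian manifold, and let $N$ be a closed connected Riemannian manifold, isometrically embedded in $\R^L$. Harmonic maps $U:M\to N$ are the critical points of the energy $E(U)=\frac12\int_M|\nabla U|^2$. Its negative gradient flow is
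\begin{equation}\label{HMHF}
\partial_tU=(\Delta U)^\top,
\end{equation}
where $\top$ denotes the projection onto $T_UN$. For closed $M$ and non-positively curved $N$, solutions are global \cite{ES}. For other targets, and $d=\dim M\geq3$, they can blow up \cite{CG,CD}. Struwe's monotonicity formula \cite{Str} leads to two kinds of singularity models. The static ones come from harmonic spheres. The others are self-similar solutions $\Phi(x/\sqrt{T-t})$ on $\R^d$, whose profiles satisfy
\begin{equation}\label{Shrinker}
(\Delta\Phi)^\top=\tfrac12x\cdot\nabla\Phi .
\end{equation}
We call a smooth non-constant solution $\Phi:\R^d\to N$ of \eqref{Shrinker} with $|\nabla\Phi|\lesssim\jb{x}$ a \emph{shrinker}.

The stable shrinkers in the literature are corotational. They are found by solving an ODE, and their stability is deduced from the spectrum of a one-dimensional Schr\"odinger operator. Glogi\'c, Kistner and Sch\"orkhuber \cite{GKS} designed rotationally symmetric targets for which the profile is explicit, and pointed to existence and stability for general targets as an open problem. In this paper we treat that problem by a variational method, which needs no symmetry of the target, the domain or the data.

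Shrinkers are critical points of the Gaussian energy
\[
F(v)=\frac12\int_{\R^d}|\nabla v|^2\rho\,dx,\qquad \rho(x)=(4\pi)^{-d/2}e^{-|x|^2/4}.
\]
The second variation at $\Phi$, in the direction of a section $V$ of $\Phi^*TN$, is
\[
I_\Phi(V)=\int_{\R^d}\Big(|\nabla V|^2-\sum_i\langle R^N(V,\partial_i\Phi)\partial_i\Phi,V\rangle\Big)\rho\,dx=-\int_{\R^d}\langle L_\Phi V,V\rangle\rho\,dx,
\]
and $L_\Phi$ is the linearization of \eqref{HMHF} in similarity variables. We write $\ind(\Phi)$ for the index of $I_\Phi$ on compactly supported sections. Translations in space and time produce the unstable modes
\begin{equation}\label{Modes}
L_\Phi\,\partial_i\Phi=\tfrac12\partial_i\Phi,\qquad L_\Phi(x\cdot\nabla\Phi)=x\cdot\nabla\Phi .
\end{equation}
We say that $\Phi$ is \emph{linearly stable} if these $d+1$ fields are linearly independent and $\ind(\Phi)=d+1$, so that there is no other instability.

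\subsection{Main results}

\subsubsection{Existence of shrinkers}

A \emph{cone of dimension $m\geq3$} is a map $\varphi(x/|x|)$ on $\R^m$, where $\varphi:\Sp^{m-1}\to N$ is smooth, harmonic and non-constant. Let $\mu(\varphi)$ be the infimum of the second variation of $E$ at $\varphi$ over sections of unit $L^2$-norm. By the sharp Hardy inequality, the cone is \emph{stable} for $E$ on $\R^m\setminus\{0\}$ if and only if $\mu(\varphi)\geq-(m-2)^2/4$. For $m=3$ its Gaussian energy is $E(\varphi)/8\pi$.

Let $k\geq3$ and identify $\Sp^k$ with $\partial(B^{k-2}\times B^3)$. Consider a continuous family $\sigma:B^{k-2}\to C^1(\Sp^2,N)$ such that $\sigma_b$ is constant for $b\in\partial B^{k-2}$. It induces a map $\Sp^k\to N$, and we call $\sigma$ a \emph{sweepout} if this map is not null-homotopic. If $\pi_k(N)\ne0$, the \emph{width}
\[
w_k(N)=\inf_\sigma\max_bE(\sigma_b)
\]
is finite. Our hypothesis on the target is
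\begin{equation}\tag{$H_{d,k}$}
\pi_k(N)\neq0,\text{ and $N$ has no stable cone of dimension $\leq d$ with } F\leq \frac{w_k(N)}{8\pi}.
\end{equation}

\begin{theorem}\label{Existence}
Let $3\leq d\leq k$ and assume $(H_{d,k})$. Then there is a shrinker $\Phi:\R^d\to N$ with $F(\Phi)\leq w_k(N)/8\pi$ and $\ind(\Phi)\leq k+1$. If $k=d$, then after a rotation $\Phi(x)=\Psi(x_1,\dots,x_m)$, where $3\leq m\leq d$ and $\Psi:\R^m\to N$ is a linearly stable shrinker.
\end{theorem}

\begin{remark}
If $\pi_2(N)\neq0$, there is a stable harmonic two-sphere \cite{SU}, and its cone is stable. Hence every closed manifold that is not aspherical carries either a stable three-dimensional cone or a shrinker on $\R^3$. Stable cones are the obstruction to regularity of stable harmonic maps. Thus the condition that removes singularities from the elliptic problem creates stable ones for the flow.
\end{remark}

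\subsubsection{Stability of shrinkers}

Let $E_0(N)$ be the infimum of the energies of non-constant harmonic maps $\Sp^2\to N$. For a map $U$ on a three-manifold $M$, a point $p$ and a scale $\la$, we write $U^{p,\la}(x)=U(\exp_p(\la x))$. We measure $C^1_\loc$-closeness by
\[
\dist(v,w)=\sum_{m\geq1}2^{-m}\min\{1,\|v-w\|_{W^{1,\infty}(B_m)}\}.
\]

\begin{theorem}\label{Stability}
Assume $(H_{3,3})$ and $w_3(N)<2E_0(N)$. Then there are $\gamma>0$ and a non-empty set $\K$ of linearly stable shrinkers $\R^3\to N$, compact in $C^\infty_\loc$ and satisfying $|\nabla\Psi|\lesssim\jb{x}^{-1}$ uniformly, with the following property.

Let $M$ be $\R^3$ or a closed Riemannian three-manifold, and let $\eta>0$. There is $\delta>0$ such that, whenever $U_0\in C^1(M,N)$ satisfies
\begin{equation}\label{Data}
\|U_0^{p,\la}-\Psi\|_{C^1(B_{1/\delta})}<\delta,\qquad \sup_{M\setminus B(p,\la/\delta)}\la|\nabla U_0|<\gamma
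\end{equation}
for some $\Psi\in\K$, $p\in M$ and $0<\la<\delta^2$, the solution of \eqref{HMHF} with $U(0)=U_0$ blows up at a time $T$ and a point $x_*$, where $|T-\la^2|\leq\eta\la^2$ and $d(p,x_*)\leq\eta\la$. Moreover,
\begin{enumerate}[\rm(i)]
\item $U$ extends smoothly to $(0,T]\times(M\setminus\{x_*\})$, and $\|\nabla U(t)\|_{L^\infty}\simeq(T-t)^{-1/2}$ as $t\to T^-$;
\item $\dist\big(U(t)^{x_*,\sqrt{T-t}},\K\big)\leq\eta$ for all $t\in[T/2,T)$;
\item every sequence $t_j\to T^-$ has a subsequence along which $U(t_j)^{x_*,\sqrt{T-t_j}}$ converges in $C^\infty_\loc$ to a shrinker.
\end{enumerate}
The data \eqref{Data} form a $C^1$-open set which meets every homotopy class of maps $M\to N$.
\end{theorem}

For $M=\R^3$ one may rescale to $\la=1$, so the theorem covers all $C^1$-small perturbations of $\Psi\in\K$. The hypotheses hold on large open sets of targets.

\begin{proposition}\label{Examples}
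The hypotheses of Theorem \ref{Stability} are satisfied by
\begin{enumerate}[\rm(i)]
\item every closed three-manifold with $\sec\leq1$ and $\Ric>\frac{16}{15}$, in particular if $\frac8{15}<\sec\leq1$;
\item every non-abelian compact connected Lie group with a bi-invariant metric;
\item every metric that is $C^\infty$-close to a metric satisfying them.
\end{enumerate}
Furthermore, $(H_{d,n})$ holds for $3\leq d\leq\min\{n,5\}$ and every metric on $\Sp^n$ that is $C^2$-close to the round one.
\end{proposition}

\begin{remark}
Rotations of the domain act on $\K$, and nothing excludes further neutral modes. Accordingly, Theorem \ref{Stability} asserts the stability of the set $\K$. We do not prove convergence to a single profile. The restriction to $d=3$ comes from Proposition \ref{Conical}. In higher dimensions one would also have to rule out lower-dimensional shrinkers and cones at spatial infinity.
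\end{remark}

\subsection{Related results}

Fan \cite{Fan} constructed corotational shrinkers $\R^d\to\Sp^d$ for $3\leq d\leq6$, and Gastel \cite{Gas} found examples in other equivariance classes. For $d\geq7$, where the equator map is a stable cone, there are no corotational shrinkers into $\Sp^d$ \cite{BW}. Corotational stability of one profile was proved with computer assistance in \cite{BD,BDS} for $d=3$, and by Angerer, Kistner and Sch\"orkhuber \cite{AKS} for $d=4,5,6$. Apart from the sphere, the closest results are \cite{GKS} and the work of Wittenstein \cite{Wit} on small rotationally symmetric perturbations of $\Sp^d$. Both concern corotational data, for which they prove asymptotic stability. Topological arguments \cite{CD} give open sets of data that blow up for general targets, but they determine neither the rate nor the profile. Shrinkers are also known as quasi-harmonic spheres \cite{LW99}; see \cite{LS} for a recent non-existence result.

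Several of our tools come from elsewhere. Karpukhin and Stern \cite{KS} produced harmonic maps of bounded index on closed domains by min-max for the penalized energy of Chen and Struwe \cite{CS}. They exclude bubbling by instability, following Hsu \cite{Hsu}. We adapt this scheme to the Gaussian energy. Our extraction of bubbles follows Lin \cite{Lin} and Lin and Wang \cite{LW99}. The idea of taking the supremum of a Gaussian functional over translations and dilations is due to Colding and Minicozzi \cite{CM12}, and was carried over to \eqref{HMHF} in \cite{BKS}. Ketover and Zhou \cite{KZ} used the same four parameters in a min-max theory for mean curvature flow. Stable cones in spheres and Lie groups are studied in \cite{ScU,Oka,LW06,Kra}. The new point for stability is a linking property of the min-max shrinker, which takes the place of a spectral gap.

\subsection{Proof of Proposition \ref{Examples}}

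A non-constant harmonic map $\varphi:\Sp^2\to N$ is a branched conformal minimal immersion, and $E(\varphi)$ is its area \cite{SU}. Let $A$ be its second fundamental form. If $\sec\leq1$, the Gauss equation and the Gauss--Bonnet theorem give
\begin{equation}\label{GB}
4\pi+\tfrac12\int|A|^2\,d\mathrm{Area}\leq E(\varphi).
\end{equation}
Hence $E_0\geq4\pi$. Equality in $E(\varphi)\geq 4\pi$ forces $\varphi$ to be a totally geodesic immersion whose tangent planes have curvature one.

(i) We may pass to the universal cover, which is diffeomorphic to $\Sp^3$ \cite{Ham}. Marques and Neves \cite[Theorem 1.1]{MN} proved that a metric on $\Sp^3$ with $\Ric>0$ and scalar curvature at least $6$ has area width at most $4\pi$, for sweepouts by embedded spheres. Area width and energy width agree within a homotopy class of sweepouts \cite{CM08}. Our scalar curvature exceeds $16/5$, so by scaling $w_3<15\pi/2<2E_0$. Now let $E(\varphi)\leq w_3$. The unit normal $\nu$ extends smoothly across the branch points. By \eqref{GB}, the second variation of $E$ in the direction $\nu$ is
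\[
\int\big(|A|^2-\Ric(\nu,\nu)\big)\,d\mathrm{Area}\leq\tfrac{14}{15}E(\varphi)-8\pi<-\pi .
\]
Since $\int_{\Sp^2}|\nu|^2=4\pi$, we get $\mu(\varphi)<-\frac14$.

(ii) Normalize the metric so that $\max\sec=1$. Let $X,Y$ be orthonormal vectors of the Lie algebra with $\sec(X,Y)=\frac14|[X,Y]|^2=1$. By maximality, $\mathrm{ad}_X^2Y=-4Y$ and $\mathrm{ad}_Y^2X=-4X$. So $X$, $Y$, $\frac12[X,Y]$ have the brackets of the unit imaginary quaternions, and they define a totally geodesic isometric immersion of the unit sphere $\Sp^3$. This map is not null-homotopic, because the closed three-form $\langle[\cdot,\cdot],\cdot\rangle$ has non-zero integral over it. Therefore $w_3\leq4\pi\leq E_0$. If $E(\varphi)\leq w_3$, the equality case shows that, up to a translation, $\varphi$ is an equator of such a three-sphere. The unit normal within that three-sphere gives $\mu(\varphi)\leq-2$.

(iii) Let $h_j\to h$ smoothly, where $h$ satisfies the hypotheses. Clearly $w_3(h_j)\to w_3(h)$. Let $\varphi_j$ be non-constant $h_j$-harmonic spheres of bounded energy. By \cite{SU}, a subsequence converges to a non-constant $h$-harmonic sphere $\varphi$, either smoothly on $\Sp^2$ or locally smoothly on $\R^2$ after blowing up. In both cases $E(\varphi)\leq\liminf E(\varphi_j)$, so $E_0$ is lower semicontinuous. If $E(\varphi_j)\leq w_3(h_j)$, then $\mu(\varphi)<-\frac14$. In the first case $\mu(\varphi_j)\to\mu(\varphi)$. In the second, take a compactly supported section on $\R^2$ with negative second variation. Transplanted to $\varphi_j$, its $L^2$-norm tends to zero, so $\mu(\varphi_j)\to-\infty$. Hence the hypotheses hold for large $j$.

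The last assertion follows from the argument of \cite{ScU,Oka}. Suppose that $\varphi:\Sp^l\to\Sp^n$ has a stable cone, where $2\leq l\leq\min\{n-1,4\}$, and put $\psi=|\nabla\varphi|$. Below, $\eta\to0$ as the metric tends to the round one. Test stability with $\psi X_a\circ\varphi$, where $X_0,\dots,X_n$ are the round gradients of the coordinate functions, and sum over $a$. This gives
\[
(n-2-\eta)\int\psi^4\leq(n+\eta)\int\Big(|\nabla\psi|^2+\tfrac{(l-1)^2}{4}\psi^2\Big).
\]
The Bochner formula and the Kato inequality $|\nabla d\varphi|^2\geq\frac l{l-1}|\nabla\psi|^2$ give
\[
\int\Big(|\nabla\psi|^2+\tfrac{(l-1)^2}{l}\psi^2\Big)\leq(1+\eta)\big(\tfrac{l-1}{l}\big)^2\int\psi^4 .
\]
Since $l\leq4$ and $\frac{n-2}n\geq\frac{l-1}{l+1}>(\frac{l-1}l)^2$, these are incompatible for small $\eta$. \qed

\subsection{Outline of the proofs}

We relax the constraint $v\in N$ by a potential and apply min-max over families that are parametrized by $B^{k+1}$. The critical points have index at most $k+1$. If they were not locally uniformly smooth, a dimension reduction would produce a cone or a line of two-spheres, and by $(H_{d,k})$ either has infinite index. This leads to Theorem \ref{Existence}.

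For $d=k=3$, the number of parameters equals the dimension of the group of translations and dilations. Let $W$ be the min-max value. We show that the translates and dilates of the min-max shrinker contain a three-sphere that is not contractible in $\{F<W\}$, and we call such maps \emph{linked}. The set $\K$ consists of all linked shrinkers of energy $W$. The inequality $w_3<2E_0$ makes them uniformly conical at infinity.

Being linked is an open condition. Hence every map near $\K$ has Gaussian energy at least $W$ at some centre and scale. For the data \eqref{Data}, monotonicity bounds the same quantity from above by $W+o(1)$. The solution is therefore almost self-similar, and it is again close to $\K$ at a smaller scale. Iterating this step proves Theorem \ref{Stability}.

\subsection{Notation and conventions}

We use $\jb{x}=\sqrt{1+|x|^2}$, and $a\lesssim b$ means $a\leq Cb$. For $X=(t,x)$ we set $Q_r(X)=(t-r^2,t)\times B_r(x)$ and $Q_r=Q_r(0,0)$. The nearest point projection onto $N$ is $\pi_N$. We pass to subsequences without relabelling. The phrase ``$r_j\to0$ slowly'' refers to a diagonal argument. From now on we assume $(H_{d,k})$ and put $\Lambda=w_k(N)/8\pi$.

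\section{Formulation of the problem}

\subsection{Functional setup}

Let $H=H^1(\R^d,\rho\,dx;\R^L)$. This space embeds compactly into $L^2(\rho\,dx)$ and satisfies the Gaussian Poincar\'e inequality. Fix a smooth function $P:\R^L\to[0,\infty)$ that vanishes exactly on $N$, equals the squared distance to $N$ near $N$, and equals $|y|^2$ for $|y|\geq R_0$. For $0<\eps\leq1$ set
\[
e_\eps(v)=\tfrac12|\nabla v|^2+\eps^{-2}P(v),\qquad F_\eps(v)=\int_{\R^d}e_\eps(v)\rho\,dx .
\]
Then $F_\eps(v)\geq c\|v\|_H^2-C$. As $\nabla^2P$ is bounded and the embedding is compact, $F_\eps$ is of class $C^2$ on $H$. We call its critical points \emph{$\eps$-profiles}, and $\ind$ denotes their Morse index. By a $0$-profile we mean a shrinker, and $e_0(v)=\frac12|\nabla v|^2$, $F_0=F$.

An $\eps$-profile with $\eps>0$ solves $\Delta p-\frac12x\cdot\nabla p=\eps^{-2}\nabla P(p)$. Testing with $(|p|-R_0)_+p/|p|$ gives $|p|\leq R_0$. Hence $p(x/\sqrt{-t})$ is a bounded solution of a semilinear heat equation. By interior estimates, all derivatives of $p$ are bounded and $e_\eps(p)\lesssim\eps^{-2}$. For a shrinker, elliptic estimates on balls of radius $\jb{x}^{-1}$ show that all derivatives grow at most polynomially. This justifies the integrations by parts below, and allows us to use the fields \eqref{Modes} in counting the index.

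\subsection{Rescaled flows}

Let $p$ be an $\eps$-profile. A \emph{rescaling} of $p$, with centre $(t_1,x_1)$, $t_1\leq0$, and factor $r>0$, is a map
\[
u(t,x)=p\Big(\frac{x_1+rOx}{\sqrt{-t_1-r^2t}}\Big),\qquad t<0,\quad O\in O(d).
\]
If $\eps=0$, then $u$ solves \eqref{HMHF}, and we put $t_*=\infty$ and $\kappa=0$. If $\eps>0$, we require $t_*:=|t_1|/r^2\geq1$, and then
\[
\partial_tu-\Delta u=-\kappa\nabla P(u),\qquad\kappa(t)=\eps^{-2}(t_*-t)^{-1}.
\]
Rescaling $u$ again with a factor at most one gives another rescaling of $p$. The density $e=\frac12|\nabla u|^2+\kappa P(u)$ satisfies
\begin{equation}\label{Local}
\partial_te=\dv(\partial_tu\cdot\nabla u)-|\partial_tu|^2+\kappa'P,\qquad
\partial_ie=\dv(\partial_iu\cdot\nabla u)-\partial_iu\cdot\partial_tu .
\end{equation}
For a positive, rapidly decaying function $G(t,x)$ it follows that
\begin{equation}\label{General}
\frac d{dt}\int eG=\int\Big(-|\partial_tu+\nabla\log G\cdot\nabla u|^2-\nabla^2\log G(\nabla u,\nabla u)+\kappa'P\Big)G+\int e\,(\partial_t+\Delta)G .
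\end{equation}
Let $G$ be the backward heat kernel with pole $(t_0,x_0)$, and put $Z(t)=Z(t;t_0,x_0)=(t_0-t)\int eG\,dx$. Then
\begin{equation}\label{Mono}
Z'(t)=-(t_0-t)\int\Big|\partial_tu-\frac{(x-x_0)\cdot\nabla u}{2(t_0-t)}\Big|^2G-\Big(1-\frac{t_0-t}{t_*-t}\Big)\int\kappa PG .
\end{equation}
By scaling, $Z(t)\to F_\eps(p)$ as $t\to-\infty$. Consequently,
\begin{equation}\label{Entropy}
Z\text{ is non-increasing and }Z\leq F_\eps(p)\qquad\text{whenever }t_0\leq t_* .
\end{equation}

The next two lemmas are versions of known facts. We prove them in the appendix.

\begin{lemma}\label{Basic}
For rescalings of profiles with $F_\eps(p)\leq\Lambda$, the following statements hold with constants depending only on $d$, $N$, $P$ and $\Lambda$.
\begin{enumerate}[\rm(i)]
\item If $R^2\leq t_*$, then $\int_{B_R(x)}e(t,\cdot)\lesssim R^{d-2}$ for all $t<0$ and $x$, and $\iint_{Q_R}|\partial_tu|^2\lesssim R^{d-2}$.
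\item There are $c_0,\theta>0$ such that $\iint_{Q_r(X)}e\leq c_0r^d$, with $r\leq1$, implies $e\lesssim r^{-2}$ on $Q_{\theta r}(X)$.
\item Suppose that the densities of a sequence $u_j$ are locally uniformly bounded on an open subset of $\{t<0\}$, and that $\kappa_j$ tends locally uniformly to a constant $\kappa_\infty\in[0,\infty]$. Then, along a subsequence, $u_j$, $\nabla u_j$ and $e_j$ converge locally uniformly there. If $\eps_j=0$ or $\kappa_\infty=\infty$, then $\kappa_jP(u_j)\to0$ and the limit $v$ is a smooth solution of \eqref{HMHF} with values in $N$. Otherwise $\partial_tv-\Delta v=-\kappa_\infty\nabla P(v)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{Index}
Let $\rho_j\to\rho_\infty$ locally uniformly be positive weights on an open set $\Omega\subset\R^d$. Let $v_j$ be critical points of $\int(\frac12|\nabla v|^2+\kappa_jP(v))\rho_j$, or of $\frac12\int|\nabla v|^2\rho_j$ among maps into $N$. Suppose that $v_j\to v$ in $C^1_\loc(\Omega)$, where $v:\Omega\to N$ is a smooth critical point of $\frac12\int|\nabla v|^2\rho_\infty$. Then the index of $v$ is at most $\liminf\ind(v_j)$.
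\end{lemma}

\section{A priori estimates}

We first show that concentration in codimension two produces a harmonic sphere. We write $x=(y,z)\in\R^2\times\R^{d-2}$.

\begin{lemma}\label{Bubble}
Let $u_j$ be rescalings of profiles with energy at most $\Lambda$ and $t_{*,j}\to\infty$. Suppose that $\nabla_zu_j\to0$ in $L^2(Q_R)$ for every $R$, and that $e_j(X_j)\to\infty$ for some $X_j\to(0,0)$. Then suitable further rescalings, with bounded centres and factors at most one, converge as in Lemma \ref{Basic}(iii) on $J\times\R^d$, for some open interval $J$, to a map $\varphi(y)$. Here $\varphi$ extends to a non-constant harmonic map $\Sp^2\to N$ with $E(\varphi)\leq4\pi\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{Local} and Lemma \ref{Basic}(i), every weak limit of the measures $e_j\,dt\,dx$ is invariant under translations in $z$. On regions where also $\partial_tu_j\to0$ in $L^2_\loc$, it is invariant under translations in $t$ as well.

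\emph{Step 1: reduction to almost static flows.} Fix $r\in(0,1)$. By Lemma \ref{Basic}(ii), $\iint_{Q_r(X_j)}e_j>c_0r^d$ for large $j$. By Lemma \ref{Basic}(i), there is $\beta\in(0,1)$, independent of $r$, such that the times $t>-\beta r^2$ contribute at most $c_0r^d/2$. Invariance in $z$ of the limit measure then gives, for large $j$,
\begin{equation}\label{Lower}
\int_{-2r^2}^{-\beta r^2/2}\int_{B_{2r}(0,z)}e_j\geq\tfrac14c_0r^d\qquad\text{for all }|z|\leq1 .
\end{equation}
Put $J_r=(-3r^2,-\beta r^2/3)$. The weak limit of $|\partial_tu_j|^2\,dt\,dx$ is finite on $Q_3$, so its mass on the closure of $J_r\times B_2$ tends to zero as $r\to0$. Choose $r_j\to0$ so slowly that \eqref{Lower} holds for $r=r_j$ and
\[
a_j:=\iint_{J_{r_j}\times B_2}\big(|\partial_tu_j|^2+r_j^{-2}|\nabla_zu_j|^2\big)\to0 .
\]
Rescale by $r_j$ about $(0,(0,z))$, and consider the integral of $|\partial_tu|^2+|\nabla_zu|^2$ over $J_1\times B_R$ for the rescaled flow. By Fubini's theorem, its mean over $|z|\leq1$ is $\lesssim R^{d-2}a_j$ if $Rr_j\leq1$. A suitable choice of $z=z_j$ therefore yields a new sequence $u_j$ with $\partial_tu_j,\nabla_zu_j\to0$ in $L^2_\loc(J_1\times\R^d)$. Its limit measure has the form $\nu(dy)\,dz\,dt$, and $\nu\neq0$ by \eqref{Lower}.

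\emph{Step 2: a smooth limit.} By Lemma \ref{Basic}(ii), there is $c_1>0$ such that the $e_j$ are uniformly bounded near every point $(t,y,z)$ with $t\in J_1$ and $\nu(\{y\})<c_1$. If $\nu$ has no atom of mass at least $c_1$, then Lemma \ref{Basic}(iii) gives a limit $v(y)$ with non-zero energy.

Otherwise we may assume that $y=0$ is such an atom, and the only one in some disc $\{|y|\leq2b\}$. The functions
\[
g_j(t,z)=\int_{|y|\leq2b}\big(|\partial_tu_j|^2+|\nabla_zu_j|^2\big)\,dy
\]
tend to zero in $L^1_\loc$. By the weak type estimate for the parabolic maximal function, there are $t_j\in(-2,-1)$ and $|z_j|\leq1$ such that
\begin{equation}\label{Maximal}
\sup_{0<r\leq1/2}r^{-d}\int_{t_j-r^2}^{t_j}\int_{|z-z_j|<r}g_j\to0 .
\end{equation}
Let
\[
m_j(r)=\max_{|y|\leq b}r^{-d}\iint_{Q_r(t_j,y,z_j)}e_j .
\]
For fixed $j$ we have $m_j(r)\to0$ as $r\to0$. For fixed small $r$ we have $\liminf_jm_j(r)\geq c(d)c_1$. Fix $0<c_2<\min\{c(d)c_1,c_0\}$, let $r_j$ be the least solution of $m_j(r)=c_2$, and let $y_j$ attain the maximum. Then $r_j\to0$. Also $y_j\to0$, since $e_j$ is bounded away from the axis.

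Rescale by $r_j$ about $(t_j,y_j,z_j)$. By \eqref{Maximal}, the new sequence satisfies $\partial_tu_j,\nabla_zu_j\to0$ in every $L^2(Q_R)$. So its limit measure is again invariant in $t$ and $z$, and gives mass at most $c_2$ to every unit cylinder. By Lemma \ref{Basic}, the sequence converges on $\{t<0\}$ to a map $v(y)$ with energy $c_2$ in $Q_1$.

\emph{Step 3: identification of the limit.} In both cases \eqref{Entropy} passes to the limit for every $t_0$. Letting $t_0\to\infty$ gives $\int_{\R^2}e(v)\leq4\pi\Lambda$. Suppose that $v$ solves $\Delta v=\kappa_\infty\nabla P(v)$ with $\kappa_\infty<\infty$. Multiplying the second identity in \eqref{Local} by $y_i$ yields
\[
2\kappa_\infty\int_{B_R}P(v)\leq R\int_{\partial B_R}e(v),
\]
and the right side tends to zero along a sequence $R\to\infty$. So $\kappa_\infty P(v)=0$, and $v$ is a bounded harmonic function. Then $e(v)=0$, a contradiction. Hence $v$ is a non-constant harmonic map into $N$ of finite energy, and it extends to $\Sp^2$ by \cite{SU}.
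\end{proof}

\begin{proposition}\label{Gradient}
There is $C>0$ such that, for every $\eps\in[0,1]$, every $\eps$-profile with $F_\eps(p)\leq\Lambda$ and $\ind(p)\leq k+1$ satisfies $e_\eps(p)\leq C\jb{x}^2$.
\end{proposition}

\begin{proof}
Suppose that $e_{\eps_j}(p_j)(x_j)/\jb{x_j}^2\to\infty$. By self-similarity, every rescaling with $t_1<0$ can be written with $t_1=-1$. Call a sequence of rescalings of the $p_j$ \emph{local} if its centres $(-1,\xi_j)$ and factors $r_j$ satisfy $r_j\jb{\xi_j}\to0$. Further rescaling, with bounded centres and factors at most one, preserves this property. For a local sequence we have $t_{*,j}\to\infty$ and $|\partial_tu_j|\leq o(1)|\nabla u_j|$ on each $Q_R$. Thus $\partial_tu_j\to0$ in $L^2(Q_R)$.

Call a local sequence \emph{singular} if $e_j(X_j)\to\infty$ for some $X_j\to(0,0)$. By assumption, singular sequences exist. Let $n$ be the largest integer for which some singular sequence has its last $n$ partial derivatives tending to zero in every $L^2(Q_R)$. We claim that some local sequence converges, on an open set, to a harmonic map of infinite index.

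Suppose first that $n\geq d-2$. Lemma \ref{Bubble} gives a local sequence converging to $\varphi(y)$, with $E(\varphi)\leq4\pi\Lambda$. The cone over $\varphi$ has $F\leq\Lambda/2$, so $\mu(\varphi)<0$ by $(H_{d,k})$. Points have zero capacity in the plane, so there is a compactly supported section on $\R^2$ with negative second variation. We multiply it by a slowly varying cutoff in $z$ and translate. This gives infinitely many negative directions with disjoint supports.

Now suppose that $m:=d-n\geq3$, and write $x=(x',x'')\in\R^m\times\R^n$. Let $Z_j(s)$ be the value of $Z$ with pole $X_j$, at time $s^2$ before the pole. These functions are monotone and bounded, so we may assume that they converge pointwise on $(0,1)$. Rescale about $X_j$ by factors $s_j\to0$. We choose them so slowly that the new sequence still satisfies $e_j(0,0)\to\infty$ and $\nabla_{x''}u_j\to0$, and that $Z_j(Rs_j)-Z_j(s_j/R)\to0$ for every $R$. Since $\partial_tu_j\to0$, formula \eqref{Mono} then gives
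\[
x'\cdot\nabla_{x'}u_j\to0\quad\text{in }L^2_\loc(\{t<0\}).
\]
Moreover, $\iint_{Q_1}e_j\geq c_0$ by Lemma \ref{Basic}(ii). If $\eps_j>0$, then $\kappa_j\to\infty$, because $e_j\lesssim\kappa_j$.

The densities $e_j$ are locally uniformly bounded on $\{t<0,\ x'\neq0\}$. Indeed, suppose that $e_j(Y_j)\to\infty$, where $Y_j$ converges to a point with $t<0$ and $x'\neq0$. Rescale about $Y_j$ by factors tending slowly to zero. In view of Lemma \ref{Basic}(i), the derivative in the fixed direction $(x'/|x'|,0)$ then tends to zero as well. This contradicts the maximality of $n$.

By Lemma \ref{Basic}(iii), $u_j$ converges on that set to $\varphi(x'/|x'|)$, where $\varphi:\Sp^{m-1}\to N$ is harmonic. By Lemma \ref{Basic}(i), the parts of $Q_1$ where $|x'|<\sigma$ or $t>-\sigma$ carry energy $O(\sigma)$. Hence $\varphi$ is not constant. By \eqref{Entropy} and Fatou's lemma, its cone has $F\leq\Lambda$, so it is unstable. A slowly varying cutoff in $x''$ and dilations again give infinitely many negative directions with disjoint supports in $\{x'\neq0\}$. This proves the claim.

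Finally, a time slice of a local sequence is a copy of $p_j$ in rescaled coordinates. In these coordinates the Gaussian weight, normalized at the origin, tends to $1$ locally uniformly, since $r_j\jb{\xi_j}\to0$. Lemma \ref{Index} gives $\ind(p_j)\to\infty$, a contradiction.
\end{proof}

The index gives no decay at infinity. This is where the width inequality enters.

\begin{proposition}\label{Conical}
Let $d=k=3$ and $w_3<2E_0$. There are $R,C>0$ such that every shrinker with $F(\Psi)\leq\Lambda$ satisfies $|\nabla\Psi(x)|\leq C/|x|$ for $|x|\geq R$.
\end{proposition}

\begin{proof}
Otherwise there are $\Psi_j$ and $\xi_j$ with $|\xi_j|\geq j$ and $|\xi_j||\nabla\Psi_j(\xi_j)|\geq j$. Let $u_j=\Psi_j(x/\sqrt{-t})$, $x_j=\sqrt j\,\xi_j/|\xi_j|$ and $t_j=-j/|\xi_j|^2$. Then $t_j\to0$ and $|\nabla u_j(t_j,x_j)|\geq\sqrt j$. By self-similarity,
\[
x_j\cdot\nabla u_j=2|t|\partial_tu_j-(x-x_j)\cdot\nabla u_j .
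\]
The right side is bounded in $L^2(Q_R(0,x_j))$ by Lemma \ref{Basic}(i). As $|x_j|\to\infty$, the derivative in the direction $x_j/|x_j|$ tends to zero there. After a translation and a rotation, Lemma \ref{Bubble} produces a non-constant harmonic sphere of energy at most $4\pi\Lambda=w_3/2<E_0$, which is impossible.
\end{proof}

\section{The min-max construction}

Let $B$ be the closed unit ball of $\R^{k+1}$. Let $\Gamma$ be the set of continuous maps $h:B\to H$ which send $\partial B$ to constant maps with values in $N$, in such a way that $h|_{\partial B}:\Sp^k\to N$ is not null-homotopic. Put
\[
W_\eps=\inf_{h\in\Gamma}\max_BF_\eps\circ h,\qquad W=\lim_{\eps\to0}W_\eps=\sup_\eps W_\eps .
\]

\begin{lemma}\label{Width}
We have $0<W_1\leq W\leq\Lambda$.
\end{lemma}

\begin{proof}
Let $\bar v=\int v\rho$. By the Poincar\'e inequality, the squared distance from $\bar v$ to $N$ is $\lesssim F_1(v)$. If $\max F_1\circ h$ were small, $\pi_N\circ\bar h$ would contract $h|_{\partial B}$ in $N$. Thus $W_1>0$.

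For the upper bound we use maps into $N$ that depend on three variables only, so we may take $d=3$. Let $\sigma$ be a sweepout and let $\eta>0$. For $\omega\in\Sp^2$ and $l\geq1$, let $m_{\omega,l}$ be the conformal dilation of $\Sp^2$ by the factor $l$ with repelling point $\omega$ and attracting point $-\omega$. Fix $l_0$ so large that every $\sigma_b\circ m_{\omega,l_0}$ has energy at most $\eta$ on the hemisphere $\{\vartheta:\vartheta\cdot\omega<0\}$. For $b\in B^{k-2}$, $\omega\in\Sp^2$ and $\tau\in[0,2]$ define
\[
h(b,\tau\omega)(x)=\sigma_b\circ m_{\omega,l}\Big(\frac{x-s\omega}{|x-s\omega|}\Big),\qquad
(l,s)=\begin{cases}(1+(l_0-1)\tau,\,0),&\tau\leq1,\\ \big(l_0,\,\frac{\tau-1}{2-\tau}\big),&1\leq\tau<2,\end{cases}
\]
and let $h(b,2\omega)$ be the constant $\sigma_b(-\omega)$. This family is continuous into $H$. Its boundary map is the one induced by $\sigma$, composed with $\omega\mapsto-\omega$. So $h\in\Gamma$, after identifying the parameter domain with $B$. In polar coordinates about $s\omega$,
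\[
F(h(b,\tau\omega))=\int_{\Sp^2}\tfrac12|\nabla(\sigma_b\circ m_{\omega,l})|^2(\vartheta)\,\Big(\int_0^\infty\rho(s\omega+r\vartheta)\,dr\Big)d\vartheta .
\]
The inner integral is at most $1/8\pi$ if $s=0$ or $\vartheta\cdot\omega\geq0$, and it is always at most $1/4\pi$. By conformal invariance of $E$, we get $F\circ h\leq(\max_bE(\sigma_b)+\eta)/8\pi$.
\end{proof}

Let $H_n\subset H$ be the space of polynomials of degree at most $n$, and let $\Pi_n$ be the orthogonal projection onto it. Then $\Pi_n\to\mathrm{Id}$ uniformly on compact sets. Fix $\eps>0$. By Sard's theorem there are $\ell_n\in H_n$, $\ell_n\to0$, such that
\[
G_n=F_\eps-\langle\ell_n,\cdot\rangle_H
\]
is a smooth coercive Morse function on $H_n$. Let $c_n$ be its min-max value over the $H_n$-valued elements of $\Gamma$. Coercivity of $F_\eps$ gives $\liminf c_n\geq W_\eps$, and projecting almost optimal families gives $\limsup c_n\leq W_\eps$. Thus $c_n\to W_\eps>0$, while $G_n=o(1)$ on the constants in $N$.

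\begin{lemma}\label{Morse}
For large $n$, the function $G_n$ has a critical point $p_n$ at the level $c_n$, of index at most $k+1$, with the following property. Let $D:B\to H_n$ be a $C^2$ map such that $D(0)=p_n$, $G_n\circ D<c_n$ on $B\setminus\{0\}$, and $G_n\circ D$ has negative definite Hessian at $0$. Then $D|_{\partial B}$ is not null-homotopic in $\{G_n<c_n\}$.
\end{lemma}

\begin{proof}
For small $a>0$, the set $\{G_n\leq c_n+a\}$ retracts onto the union $Y$ of $\{G_n\leq c_n-a\}$ and the descending cells of the critical points at the level $c_n$; see \cite[\S3]{Mil}. Suppose that the lemma fails. Then each of these points either has index larger than $k+1$, or has index $k+1$ and admits a map $D$ as above with null-homotopic boundary.

Consider a point of the second kind, and take Morse coordinates, $G_n=c_n-|\xi|^2+|\zeta|^2$. The $\xi$-component of $D$ has invertible differential at $0$. First shrink $\partial B$ to a small sphere, then shrink $\zeta$ to zero, and then project radially. This homotopy stays in $\{G_n<c_n\}$, and it turns $D|_{\partial B}$ into a map of degree $\pm1$ onto the boundary of the descending cell. So that boundary is null-homotopic in $\{G_n<c_n\}$.

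Now take a family in $\Gamma$ with values in $\{G_n\leq c_n+a\}$ and retract it into $Y$. By cellular approximation, we can push it off the cells of dimension larger than $k+1$. On the remaining cells we compose it with the null-homotopies just found. Its values on $\partial B$ do not change, and the new family has maximum less than $c_n$. This contradicts the definition of $c_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Existence}]
The points $p_n$ are bounded in $H$, and for $w\in H_n$ they satisfy
\[
\langle p_n,w\rangle_H=\int\big(p_n-\eps^{-2}\nabla P(p_n)\big)\cdot w\,\rho+\langle\ell_n,w\rangle_H .
\]
By the compact embedding, a subsequence converges in $H$ to an $\eps$-profile $p_\eps$ with $F_\eps(p_\eps)=W_\eps$. Since $F_\eps\in C^2(H)$, we have $\ind(p_\eps)\leq k+1$.

By Lemma \ref{Width} and Proposition \ref{Gradient}, $e_\eps(p_\eps)\leq C\jb{x}^2$. Lemma \ref{Basic}(iii) gives a sequence $\eps\to0$ along which
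\begin{equation}\label{Limit}
p_\eps\to\Phi\ \text{ in }C^1_\loc,\qquad\eps^{-2}P(p_\eps)\to0\ \text{ locally uniformly},
\end{equation}
where $\Phi$ is a smooth solution of \eqref{Shrinker}. By dominated convergence, $F(\Phi)=W\in(0,\Lambda]$. By Lemma \ref{Index}, $\ind(\Phi)\leq k+1$.

Let $k=d$, and rotate so that $\Phi(x)=\Psi(x')$, with $x'\in\R^m$ and $m$ minimal. Then $\partial_1\Psi,\dots,\partial_m\Psi$ are linearly independent. Also $Y=x'\cdot\nabla\Psi\neq0$, since $\Psi$ is smooth and not constant. So $\ind(\Psi)\geq m+1$ by \eqref{Modes}. The $d-m$ fields $x_jY$, $j>m$, are eigenfields of $L_\Phi$ with eigenvalue $\frac12$. They are $I_\Phi$-orthogonal to each other and to all fields depending only on $x'$. Hence $\ind(\Psi)+d-m\leq d+1$, and $\Psi$ is linearly stable.

Finally, suppose that $m\leq2$. Letting $t_0\to\infty$ in \eqref{Entropy} shows that $\int_{\R^m}|\nabla\Psi|^2<\infty$. Multiplying \eqref{Shrinker} by $Y$ and integrating gives $\int_{B_R}|Y|^2\leq R\int_{\partial B_R}|\nabla\Psi|^2$. The right side tends to zero along a sequence, so $Y=0$, a contradiction.
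\end{proof}

\section{Linked shrinkers}

From now on $d=k=3$ and $w_3<2E_0$. For $q=(a,\sigma)\in\R^3\times\R$ we put
\[
v_q(x)=v(a+e^\sigma x).
\]
This defines an action of the group of translations and dilations, which we identify with $\R^4$. Let $\mathcal X$ be the set of $N$-valued elements of $H$. We call a $C^1$ map $v:\R^3\to N$ with $|\nabla v|\lesssim\jb{x}$ \emph{linked} if the sphere
\[
S_v:\partial B\to\mathcal X,\qquad q\mapsto v_q,
\]
lies in $\mathcal X\cap\{F<W\}$ and is not null-homotopic there. In particular,
\begin{equation}\label{Linked}
v\text{ linked}\quad\Longrightarrow\quad F(v_q)\geq W\ \text{ for some $q$ in the interior of }B .
\end{equation}
We define
\[
\K=\{\Psi:\ \Psi\text{ is a linked shrinker and }F(\Psi)=W\}.
\]
This set is invariant under orthogonal transformations of the domain.

\begin{lemma}\label{Orbit}
Let $\Psi$ be a shrinker with $F(\Psi)\leq\Lambda$. Then $F(\Psi_q)<F(\Psi)$ for all $q\neq0$, and the Hessian of $q\mapsto F(\Psi_q)$ at $0$ is negative definite.
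\end{lemma}

\begin{proof}
By Proposition \ref{Conical}, $\nabla\Psi$ decays at infinity. Hence $a\cdot\nabla\Psi\neq0$ for $a\neq0$. Also $x\cdot\nabla\Psi\neq0$. So the four fields \eqref{Modes} are independent, and $I_\Psi$ is negative definite on their span. This is the claim about the Hessian.

For the flow $\Psi(x/\sqrt{-t})$ we have $F(\Psi_q)=Z(-1;t_0,a)$ with $t_0=e^{2\sigma}-1$. By \eqref{Entropy}, this is at most $F(\Psi)$. If equality holds, then \eqref{Mono} vanishes for all $t\leq-1$, which means that
\[
t_0|t|^{-1/2}\,x\cdot\nabla\Psi+a\cdot\nabla\Psi=0\qquad\text{for all }t\leq-1 .
\]
This forces $a=0$ and $t_0=0$.
\end{proof}

\begin{lemma}\label{Path}
Let $v_j\to v$ in $C^1_\loc$, where $v$ takes values in $N$ and the $v_j$ are uniformly bounded. Let $\eps_j\in[0,1]$ and suppose that $e_{\eps_j}(v_j)\leq C\jb{x}^2$. Assume that $\eps_j^{-2}P(v_j)\to0$ locally uniformly, or that $\eps_j=0$ and $v_j$ takes values in $N$. Then, for every $c>0$ and all large $j$, there is a path $w^\tau$ from $v_j$ to $v$ such that $(\tau,q)\mapsto w^\tau_q\in H$ is continuous and
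\[
F_{\eps_j}(w_q^\tau)\leq F(v_q)+c\qquad\text{for all }q\in B .
\]
If $v_j$ takes values in $N$, then so does $w^\tau$.
\end{lemma}

\begin{proof}
Let $\pi_R$ be the nearest point projection of $\R^3$ onto $\overline{B_R}$. Join $v_j$ to $v_j\circ\pi_R$ through the maps $v_j\circ\pi_{R'}$, $R'\in[R,\infty]$, and do the same for $v$. Join the two truncated maps by
\[
\Big[\pi_N\big((1-\tau)\pi_Nv_j+\tau v\big)+(1-\tau)(v_j-\pi_Nv_j)\Big]\circ\pi_R,\qquad\tau\in[0,1].
\]
At each point of $B_R$, the value of $P$ along this path is at most $P(v_j)$. So on $B_R$ all these maps tend to $v$ in $C^1$, and their potential terms tend to zero, uniformly along the path. Outside $B_R$ their densities are at most $C'\jb{x}^2$ for large $j$, with $C'$ independent of $R$. It suffices to take first $R$ and then $j$ large. Continuity follows from dominated convergence.
\end{proof}

\begin{proposition}\label{K}
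\begin{enumerate}[\rm(i)]
\item $\K$ is not empty.
\item Every $\Psi\in\K$ is linearly stable.
\item $\K$ is compact in $C^\infty_\loc$. Its elements satisfy $|\nabla\Psi|\leq C_*\jb{x}^{-1}$ for some constant $C_*$, and their higher derivatives are uniformly bounded.
\item There is $\eta_0>0$ such that every $v\in C^1(\R^3,N)$ with $|\nabla v|\leq3C_*$ and $\dist(v,\K)\leq\eta_0$ is linked.
\item As $\eta\to0$, we have $\omega_0(\eta):=\sup\{|q|:\ |q|\leq3,\ \dist(\Psi_q,\K)\leq\eta\text{ for some }\Psi\in\K\}\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We show that the shrinker $\Phi$ in \eqref{Limit} is linked. Put $f(q)=F(\Phi_q)$ and $f_\eps(q)=F_\eps((p_\eps)_q)$. Then
\[
f_\eps(q)=\int\Big(\tfrac12e^{2\sigma}|\nabla p_\eps|^2+\eps^{-2}P(p_\eps)\Big)e^{-3\sigma}\rho\big(e^{-\sigma}(x-a)\big)\,dx ,
\]
so $f_\eps\to f$ in $C^2(B)$ by dominated convergence. For fixed $\eps$, let $p_n\to p_\eps$ be the points from Lemma \ref{Morse}, and define
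\[
D_n(q)=p_n+\Pi_n\big((p_\eps)_q-p_\eps\big).
\]
All derivatives of $p_\eps$ are bounded, so $q\mapsto(p_\eps)_q$ is $C^2$ into $H$. Therefore $G_n\circ D_n\to f_\eps$ in $C^2(B)$. Moreover, $G_n\circ D_n$ has a critical point at $0$. By Lemma \ref{Orbit}, the map $D_n$ satisfies the assumptions of Lemma \ref{Morse} if $\eps$ is small and $n$ is large.

Suppose that $\Phi$ is not linked. By Lemma \ref{Orbit}, $S_\Phi$ lies in $\{F<W\}$. So it extends to a map $B\to\mathcal X$ with $F\leq W-3c$ for some $c>0$. On $\mathcal X$ we have $F_\eps=F$. By Lemma \ref{Path}, for small $\eps$ the sphere $q\mapsto(p_\eps)_q$ extends to a map $h:B\to H$ with $F_\eps\circ h\leq W-2c$. Fix such an $\eps$ with $W_\eps>W-c$. Then $p_n+\Pi_n(h-p_\eps)$ extends $D_n|_{\partial B}$ and converges uniformly to $h$. As $c_n\to W_\eps$, it lies in $\{G_n<c_n\}$ for large $n$. This contradicts Lemma \ref{Morse}.

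(ii) The fields \eqref{Modes} are independent by Lemma \ref{Orbit}. If $\ind(\Psi)\geq5$, there is a compactly supported $V$ that is $I_\Psi$-orthogonal to them and has $I_\Psi(V)<0$. Let $\Psi^\tau=\pi_N(\Psi+\tau V)$. The function $(\tau,q)\mapsto F(\Psi^\tau_q)$ has a non-degenerate local maximum at $(0,0)$. Together with Lemma \ref{Orbit}, this gives $F(\Psi_q^\tau)<W$ for all $(\tau,q)\neq(0,0)$ with $q\in B$ and $|\tau|$ small. Thus $S_\Psi$ is null-homotopic in $\mathcal X\cap\{F<W\}$, a contradiction.

(iii) The gradient bound follows from (ii) and Propositions \ref{Gradient} and \ref{Conical}. Parabolic estimates for $\Psi(x/\sqrt{-t})$ bound the higher derivatives. If $\Psi_j\in\K$ converge to $\Psi$, then $\Psi$ is a shrinker with $F(\Psi)=W$. By Lemmas \ref{Orbit} and \ref{Path}, the spheres $S_{\Psi_j}$ and $S_\Psi$ are homotopic in $\mathcal X\cap\{F<W\}$ for large $j$. So $\Psi\in\K$.

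(iv) Otherwise, by (iii), there are maps $v_j$ that are not linked, satisfy $|\nabla v_j|\leq3C_*$, and converge in $C^1_\loc$ to some $\Psi\in\K$. This contradicts Lemmas \ref{Orbit} and \ref{Path} in the same way.

(v) By compactness, it suffices to show that $\Psi\in\K$ and $\Psi_q\in\K$ imply $q=0$. This follows from Lemma \ref{Orbit}.
\end{proof}

By (iv) and \eqref{Linked}, the elements of $\K$ locally minimize the entropy $\sup_qF(v_q)$. This is the property that controls the flow.

\section{The nonlinear time evolution}

\subsection{Preliminaries}

Let $M$ be as in Theorem \ref{Stability}. If $M$ is closed, fix $r_M>0$ such that every $\exp_p$ is a $2$-Lipschitz embedding on $B_{2r_M}$. The values of $U^{p,\la}(x)$ for $|\la x|>r_M$ will play no role. As $\K$ is $O(3)$-invariant, neither will the choice of an orthonormal basis of $T_pM$. Put
\[
Z_M(U;p,r)=\frac{r^2}2\int_M|\nabla U|^2\,\chi(d_p)^2(4\pi r^2)^{-3/2}e^{-d_p^2/4r^2},
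\]
where $d_p=d(p,\cdot)$ and $\chi$ is a cutoff that equals $1$ on $[0,r_M]$ and is supported in $[0,2r_M)$. If $M=\R^3$, we take $\chi=1$. Identity \eqref{General} is valid on $M$. Since $\nabla^2d_p^2=2g+O(d_p^2)$, it shows that solutions of \eqref{HMHF} satisfy
\begin{equation}\label{MonoM}
\frac d{dt}Z_M\big(U(t);p,\sqrt{t_0-t}\big)\leq C(t_0-t)\|\nabla U(t)\|_{L^\infty}^2\qquad\text{for }0<t_0-t\leq1 .
\end{equation}
By Bochner's formula, there is $A=A(N)$ such that
\begin{equation}\label{Bochner}
(\partial_t-\Delta)|\nabla U|^2\leq A|\nabla U|^4+C_M|\nabla U|^2,
\end{equation}
with $C_M=0$ on $\R^3$. We fix $\gamma\in(0,C_*)$ with $A\gamma^2\leq\frac1{16}$, and set $R_*=2C_*/\gamma$.

Let $u$ solve \eqref{HMHF} on $[0,s]\times\R^3$, where $s\leq1$, with $|\nabla u|\leq3C_*$. Duhamel's formula gives
\begin{equation}\label{Duhamel}
\|u(t)-e^{t\Delta}u(0)\|_{W^{1,\infty}}\lesssim\sqrt t .
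\end{equation}
By \eqref{Duhamel}, \eqref{Bochner} and the maximum principle,
\begin{equation}\label{Far}
|\nabla u(0)|\leq\gamma\quad\Longrightarrow\quad|\nabla u(t)|^2\leq\frac{\gamma^2}{1-t/16}.
\end{equation}

We call $(p,\la)$ an \emph{$\eta$-frame} for $U\in C^1(M,N)$ if
\[
\la|\nabla U|\leq2C_*\ \text{ on }M,\qquad\la|\nabla U|\leq\gamma\ \text{ on }M\setminus B(p,R_*\la),\qquad\dist(U^{p,\la},\K)\leq\eta .
\]

\subsection{One step of the evolution}

\begin{lemma}\label{Step}
There are $s\in(0,\frac14)$, $\eta_1>0$ and a function $\omega:(0,\eta_1]\to(0,s/2]$ with $\omega(\eta)\to0$ as $\eta\to0$, such that for each $\eta\leq\eta_1$ there is $\delta_1>0$ with the following property. Let $\la\leq\delta_1$ and let $(p,\la)$ be an $\eta$-frame for $U(0)$. Then the solution $U$ exists on $[0,s\la^2]$ and satisfies $\la|\nabla U|\leq3C_*$. If in addition
\begin{equation}\label{Upper}
Z_M(U(t);p',r)\leq W+\delta_1\qquad\text{for }t\in[0,s\la^2],\ d(p',p)\leq2\la,\ r\in[\la/3,3\la],
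\end{equation}
then $U(s\la^2)$ has an $\eta$-frame $(\hat p,\hat\la)$ with
\[
d(\hat p,p)\leq\omega(\eta)\la,\qquad|\hat\la^2/\la^2-(1-s)|\leq\omega(\eta).
\]
\end{lemma}

\begin{proof}
For small $s$, the first assertion follows from \eqref{Bochner}. By \eqref{Duhamel} and Proposition \ref{K}(iii), we can fix $s$ and $\eta_1$ so small that every solution $u$ on $[0,s]\times\R^3$ with $|\nabla u|\leq3C_*$ and $\dist(u(0),\K)\leq\eta_1$ satisfies $\dist(u(s),\K)\leq\eta_0$. Put $\omega(\eta)=C\omega_0(\eta)+\eta$, with a large absolute constant $C$, and decrease $\eta_1$ so that $\omega\leq s/2$.

Fix $\eta\leq\eta_1$, and suppose that the conclusion fails for solutions $U_j$ with frames $(p_j,\la_j)$ and $\delta_1=1/j$. The flows $U_j(\la_j^2t)^{p_j,\la_j}$ converge locally uniformly on $[0,s]\times\R^3$, and smoothly for $t>0$, to a solution $u$. It satisfies $|\nabla u|\leq3C_*$ and $\dist(u(0),\K)\leq\eta$. Hence $u(s)$ is linked, by Proposition \ref{K}(iv). By \eqref{Linked}, there is $q=(a,\sigma)$ in the interior of $B$ with $F(u(s)_q)\geq W$.

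Put $t_0=s+e^{2\sigma}$ and consider $Z(t)=Z(t;t_0,a)$ for the flow $u$. Then $Z(s)=F(u(s)_q)\geq W$, while \eqref{Upper} gives $Z\leq W$ on $(0,s]$. Since $Z$ is non-increasing, it is identically $W$. By \eqref{Mono},
\[
u(t,x)=\Psi\Big(\frac{x-a}{\sqrt{t_0-t}}\Big)\qquad\text{for }t\in[0,s],
\]
where $\Psi=u(s)_q$ is a shrinker with $F(\Psi)=W$.

We check that $\Psi$ is linked. By Lemma \ref{Orbit}, $F(u(s)_{q'})<W$ for all $q'\neq q$. The spheres $S_{u(s)}$ and $S_\Psi$ are the images, under $q'\mapsto u(s)_{q'}$, of $\partial B$ and of its translate by $q$ in the group. Both of these spheres have degree one around $q$, so they are homotopic in $\R^4\setminus\{q\}$. As $u(s)$ is linked, so is $\Psi$. Therefore $\Psi\in\K$.

Next, $u(0)=\Psi_{q_0}$ with $q_0=(-a/\sqrt{t_0},-\frac12\log t_0)$, and $|q_0|\leq3$. Thus $|q_0|\leq\omega_0(\eta)$, which gives $|a|\leq\omega(\eta)$ and $|e^{2\sigma}-(1-s)|=|t_0-1|\leq\omega(\eta)$.

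Set $\hat p_j=\exp_{p_j}(\la_ja)$ and $\hat\la_j=e^\sigma\la_j$. It remains to show that this is an $\eta$-frame for $U_j(s\la_j^2)$ when $j$ is large. The maps $U_j(s\la_j^2)^{\hat p_j,\hat\la_j}$ converge to $\Psi$ in $C^1_\loc$, which gives the third condition. Suppose that one of the two gradient conditions fails at points $y_j$. If $d(y_j,p_j)/\la_j$ is bounded, we contradict $|\nabla\Psi|\leq C_*\jb{x}^{-1}$ and the choice of $R_*$. If $d(y_j,p_j)/\la_j\to\infty$, we rescale about $y_j$ and obtain a limit flow with initial gradient at most $\gamma$. Then \eqref{Far} yields
\[
\limsup_j\hat\la_j^2|\nabla U_j(s\la_j^2,y_j)|^2\leq\frac{1-s/2}{1-s/16}\,\gamma^2<\gamma^2,
\]
again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Stability}}

The properties of $\K$ are contained in Proposition \ref{K}. We may assume that $\eta$ is small. Take $\eta'\leq\eta_1$ much smaller than $\eta$, let $\delta_1\le\eta'$ correspond to $\eta'$ in Lemma \ref{Step}, and take $\delta$ much smaller than $\delta_1$.

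\emph{Iteration.} By \eqref{Data}, $(p_0,\la_0)=(p,\la)$ is an $\eta'$-frame for $U_0$. Put $t_0=0$. Suppose that Lemma \ref{Step} has produced $\eta'$-frames $(p_i,\la_i)$ at the times $t_i$ for $i\leq n$, where $t_{i+1}=t_i+s\la_i^2$. Then $\la_{i+1}^2\leq(1-s/2)\la_i^2$ for $i<n$, and $U$ exists up to $t_{n+1}$. We verify \eqref{Upper} for the next step.

Let $t\in[t_n,t_{n+1}]$, $d(p',p_n)\leq2\la_n$ and $r\in[\la_n/3,3\la_n]$, and put $\bar t=t+r^2$. For $t'\in[t_i,t_{i+1}]$ with $t'\leq t$, we have $\bar t-t'\lesssim\la_i^2$ and $|\nabla U(t')|\lesssim\la_i^{-1}$. So the right side of \eqref{MonoM}, with pole $(\bar t,p')$, is uniformly bounded on $[0,t]$. Hence
\[
Z_M(U(t);p',r)\leq Z_M\big(U_0;p',\sqrt{\bar t}\,\big)+C\la^2 .
\]
Here $\bar t\simeq\la^2$ and $d(p',p)\lesssim\la$, with constants independent of $n$. By \eqref{Data} and Lemma \ref{Orbit}, the right side is at most $W+o(1)$ as $\delta\to0$. This proves \eqref{Upper}, so the iteration continues indefinitely.

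The times $t_n$ converge to some $T$, and the points $p_n$ to some $x_*$. Summing geometric series gives $T-t_n\leq2\la_n^2$ and
\begin{equation}\label{Parameters}
T-t_n=\big(1+O(\omega(\eta'))\big)\la_n^2,\qquad d(p_n,x_*)=O(\omega(\eta'))\la_n .
\end{equation}
This yields the bounds on $T$ and $x_*$, and the estimate $|\nabla U(t)|\lesssim(T-t)^{-1/2}$. For $n\geq1$, parabolic regularity bounds all scale-invariant derivatives of $U$ uniformly on $[t_n,t_{n+1}]$.

\emph{Proof of (ii).} Note that $t_1<T/2$. Consider any sequence of solutions as above with $\eta'\to0$, and any sequence of indices $n\geq1$. Rescaled by $(p_n,\la_n)$ from the time $t_n$, these flows subconverge smoothly on $[0,s]\times\R^3$ to a solution with bounded gradient and initial value $\Psi\in\K$. By uniqueness, this solution is $\Psi(x/\sqrt{1-t})$. In view of \eqref{Parameters}, statement (ii) follows for small $\eta'$. As $\K$ is compact and contains no constant map, we also obtain $|\nabla U(t)|\gtrsim(T-t)^{-1/2}$ at some point within distance $O(\sqrt{T-t})$ of $x_*$.

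\emph{Proof of (iii).} By \eqref{MonoM} and the gradient bound, $Z_M(U(t);x_*,\sqrt{T-t})$ has a limit as $t\to T^-$. The parabolic rescalings about $(T,x_*)$ subconverge smoothly, and each limit has constant $Z$. By \eqref{Mono} it is self-similar, and by (ii) it is not constant.

\emph{Proof of (i).} It remains to prove regularity at a point $x\neq x_*$. On a small fixed ball around $x$, the distance to $p_n$ divided by $\la_n$ tends to infinity. By compactness and \eqref{Far}, we have $\la_n|\nabla U|\leq2\gamma$ on that ball, for $t\in[t_n,t_{n+1}]$ and large $n$. Thus $|\nabla U|^2\leq8\gamma^2/(T-t)$ there for $t$ near $T$.

By \eqref{Bochner} and $A\gamma^2\leq\frac1{16}$, the function $(T-t)^{3/4}|\nabla U|^2$ is then a subsolution of the heat equation near $(T,x)$. It is integrable, so by the parabolic mean value inequality it is bounded on a smaller neighbourhood. Now the coefficient $A|\nabla U|^2+C_M$ in \eqref{Bochner} is bounded by an integrable function of $t$. Removing it with an integrating factor and repeating the argument shows that $|\nabla U|$ is bounded near $(T,x)$. Smoothness follows from parabolic regularity.

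\emph{The set of data.} Condition \eqref{Data} is open in $C^1$. Every homotopy class contains a smooth map $f$ with bounded gradient that equals $\Psi(0)$ near $p$. Choose a smooth compactly supported $\zeta:[0,\infty)\to[0,\infty)$ such that $\zeta(r)=r$ for $r\leq1/\delta$, $|\zeta'|\leq1$, and $|\zeta'(r)|\leq\delta$ whenever $r>1/\delta\geq\zeta(r)$. The map $v(x)=\Psi(\zeta(|x|)x/|x|)$ equals $\Psi$ on $B_{1/\delta}$, satisfies $|\nabla v|\lesssim\delta$ outside that ball, and equals $\Psi(0)$ near infinity. Inserting $v$ into $f$ at $p$, at a sufficiently small scale $\la$, gives a map satisfying \eqref{Data}. It is homotopic to $f$ through the maps obtained by replacing $\zeta$ with $\tau\zeta$, $\tau\in[0,1]$. \qed

\appendix
\section{}

\subsection{Proof of Lemma \ref{Basic}}

(i) The first bound is \eqref{Entropy} with $t_0=t+R^2$. For the second, integrate the first identity in \eqref{Local} against a squared cutoff, and use $\kappa'\leq\kappa/t_*$.

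(ii) This is the small energy theorem of \cite{Str,CS}. We check that the time dependence of $\kappa$ does not affect its proof. For $\eps>0$,
\[
(\partial_t-\Delta)e=-|\nabla^2u|^2-\kappa^2|\nabla P|^2-2\kappa\nabla^2P(\nabla u,\nabla u)+\kappa'P .
\]
Near $N$ we have $|\nabla P|^2=4P$ and $\nabla^2P\geq-C\sqrt P$. Away from $N$ we have $\kappa\lesssim e$. Since $\kappa'\leq\kappa$, it follows that
\[
(\partial_t-\Delta)e\leq Ce^2+e .
\]
For $\eps=0$ this is Bochner's formula.

Let $X=(t,x)$ and let $Q_{r'}(t',x')\subset Q_{2\theta r}(X)$. Apply \eqref{Entropy} with pole $(t'+r'^2,x')$, and average over earlier times in $[t-6\theta^2r^2,t-5\theta^2r^2]$. Using (i) for the Gaussian tail, we get
\[
r'^{-d}\iint_{Q_{r'}(t',x')}e\lesssim\theta^{-d}\big(c_0+e^{-c/\theta^2}\big).
\]
The right side is small if first $\theta$ and then $c_0$ are small. If the conclusion failed, the usual point selection would give such a cylinder with $e(t',x')=r'^{-2}$ and $e\leq4r'^{-2}$ on it. The mean value inequality would then bound the left side from below by a fixed constant, a contradiction.

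(iii) If $\eps_j=0$ or $\kappa_\infty<\infty$, the claim follows from linear parabolic estimates. If $\kappa_\infty=\infty$, then $u_j$ is close to $N$, and locally
\[
(\partial_t-\Delta)P(u_j)\leq-4\kappa_jP(u_j)+C\sqrt{P(u_j)}\leq-2\kappa_jP(u_j)+C/\kappa_j .
\]
A barrier argument gives $P(u_j)\lesssim\kappa_j^{-2}$ on compact subsets. Hence $\kappa_jP(u_j)\to0$, and $\kappa_j\nabla P(u_j)$ is bounded. Parabolic $L^p$ estimates give the convergence. The limit takes values in $N$, and $\partial_tv-\Delta v$ is normal to $N$. So $v$ solves \eqref{HMHF}, and it is smooth because its gradient is bounded. \qed

\subsection{Proof of Lemma \ref{Index}}

Let $V_1,\dots,V_m$ be compactly supported sections of $v^*TN$ on whose span the second variation is negative definite. For each $x$, project the vector $V_i(x)\in\R^L$ onto $TN$ to obtain a vector field on $N$. Lift it horizontally, with respect to the normal connection, to a field $X_i(x,\cdot)$ on a tubular neighbourhood of $N$. The flows of these fields preserve the distance to $N$, and hence $P$.

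For small $\tau\in\R^m$, let $v_j^\tau(x)$ be the image of $v_j(x)$ under the time-one flow of $\sum_i\tau_iX_i(x,\cdot)$, and define $v^\tau$ in the same way. The potential term does not depend on $\tau$. The change in the Dirichlet term involves only $v_j$ and $\nabla v_j$ on a fixed compact set. So, as a function of $\tau$, it converges in $C^2$ to the corresponding function for $v$. Its Hessian at $\tau=0$ is therefore negative definite for large $j$. As $v_j$ is critical, this Hessian is the second variation at $v_j$ on the fields $X_i(\cdot,v_j)$. Thus $\ind(v_j)\geq m$. \qed

\end{document}
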